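\documentclass{amsproc}

\usepackage{amssymb}
\usepackage{amsmath}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{addendum}[equation]{Addendum}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\DB}{\underline{\Omega}}
\newcommand{\mot}{\mathrm{mot}}
\newcommand{\AH}{\mathrm{AH}}

\begin{document}

\title{Negative $K$-theory and zero-cycles\\ of varieties of klt type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section*{Introduction}

The $K$-groups of a complex variety of dimension $n$ vanish in degrees below $-n$~\cite{chsw}, and in all negative degrees if the variety is smooth. Burke, Popa, and Shen~\cite{bps} have recently conjectured that, rationally, the remaining negative $K$-groups are governed by the weights in singular cohomology. For projective varieties, they verified this in degrees $-n$ and $-n+1$ and, if the singularities are isolated and of klt type, in degree $-n+2$. In this paper, we allow arbitrary singularities of klt type, and we also treat degree $-n+3$. The results follow from two theorems on motivic cohomology, one for the top degree in every weight and one for weight two. As an application, we show that the Levine-Weibel Chow group of zero-cycles of a projective variety of klt type is isomorphic to the Chow group of a resolution.

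A normal variety $X$ is of \emph{klt type} if there is an effective $\Q$-divisor $\Delta$ such that the pair $(X,\Delta)$ is Kawamata log terminal. Such a variety has rational singularities, and the converse holds for Gorenstein varieties. We write $H^b(X)$ for singular cohomology with rational coefficients, $W$ for its weight filtration, and $KH$ for homotopy $K$-theory. Pre-$m$-rational singularities refine rational singularities, which are the case $m=0$; their definition is recalled in Sect.~\ref{proofs}.

\begin{introthm}\label{main}Let $X$ be a complex projective variety of klt type of dimension $n$, and let $s$ be the dimension of its singular locus.

(i) If $n \geqslant 3$, then there are isomorphisms
$$K_{-n+2}(X)_{\Q} \xrightarrow{\sim} KH_{-n+2}(X)_{\Q} \xrightarrow{\sim} \gr_2^W H^n(X).$$

(ii) Let $i \geqslant n-3$ be a positive integer with $(n,i) \neq (4,1)$. If $W_{b-i}H^b(X)$ is zero for all $b \leqslant 2n-i$, then $KH_{-i}(X)_{\Q}$ is zero.

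(iii) If $n \geqslant 4$ and $X$ has pre-$1$-rational singularities, then $KH_{-i}(X)_{\Q}$ is zero for $i \geqslant n-3$, and $K_{-i}(X)_{\Q}$ is zero for $i \geqslant \max\{s,n-3\}$.
\end{introthm}

All three statements are conjectured in~\cite{bps}, where~(i) and the part of~(iii) with $i \geqslant n-2$ are proved for $s = 0$. We point out that the conjectures are also made for varieties that are not of klt type, and that we do not prove them in this generality. For threefolds with isolated rational singularities, the known proof of~(i) assumes Bloch's conjecture on zero-cycles on surfaces.

The group $KH_{-i}(X)_{\Q}$ is the direct sum over $j \geqslant 0$ of the cdh-motivic cohomology groups $H^{2j+i}(X,\Q(j))$, and $H^k(X,\Q(j))$ is zero for $k > n+j$. The next result determines the groups with $k = n+j$.

\begin{introthm}\label{topdegree}Let $X$ be a complex projective variety of klt type of dimension $n$, and let $f \colon Y \to X$ be a resolution. Then for all $j \geqslant 0$, the map
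$$f^* \colon H^{n+j}(X,\Q(j)) \to H^{n+j}(Y,\Q(j))$$
is an isomorphism. In particular, $H^{n+j}(X,\Q(j))$ is zero for $j < n$.
\end{introthm}

The last statement is the borderline vanishing conjectured in~\cite{bps}. It was known for $j \leqslant 1$, and for $j=2$ if the singularities are isolated. We show in Addendum~\ref{quasiprojective} that it also holds for quasi-projective varieties.

In weights zero and one, motivic cohomology can be expressed in terms of Hodge theory. For varieties of klt type, the same is true in weight two in high degrees. In the following statement, $\Hom$ and $\Ext$ are formed in the category of graded-polarizable rational mixed Hodge structures. The duality condition $D_m$ of Park and Popa~\cite{parkpopa} holds for normal varieties with pre-$m$-rational singularities.

\begin{introthm}\label{weighttwo}Let $X$ be a complex projective variety of klt type of dimension $n$. Then for all $k \geqslant 6$, there is a natural exact sequence
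$$0 \to \Ext^1(\Q(-2),H^{k-1}(X)) \to H^k(X,\Q(2)) \to \Hom(\Q(-2),H^k(X)) \to 0.$$
If $X$ satisfies $D_m$, then $H^k(X,\Q(2))$ is zero whenever $k \geqslant 5$ and either $m \geqslant 2$ or $k \geqslant n+2-m$.
\end{introthm}

The second statement is the weight two case of the vanishing conjectured in~\cite{bps} under the condition $D_m$. The first implies their conjectures on $H^k(X,\Q(2))$ under hypotheses on weights, for $k \geqslant 6$.

Finally, let $\CH_0^{LW}(X)$ be the Chow group of zero-cycles of Levine and Weibel~\cite{levineweibel}. It is generated by the smooth closed points of $X$, and it surjects onto the Chow group of a resolution, in general with a large kernel. The following result holds with integral coefficients.

\begin{introthm}\label{zerocycles}Let $X$ be a complex projective variety of klt type, and let $Y \to X$ be a resolution. Then the canonical map
$$\CH_0^{LW}(X) \to \CH_0(Y)$$
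is an isomorphism.
\end{introthm}

For surfaces with rational singularities, this is a theorem of Krishna and Srinivas~\cite{krishnasrinivas}. In higher dimensions, and under restrictions on the singular locus, Krishna~\cite{krishna} and Morrow~\cite{morrow} have compared the left-hand side with the $K$-theory of $Y$ relative to thickenings of the exceptional divisor. In Thm.~\ref{zerocycles}, no relative term remains and the singular locus is arbitrary.

We outline the proofs. In Sect.~\ref{contractions}, we connect $X$ to a resolution by birational morphisms, each of which has its exceptional locus inside a single divisor of klt type. The minimal model program has been used in a similar way for differential forms by Greb, Kebekus, Kov\'acs, and Peternell~\cite{gkkp}, for dual complexes by de~Fernex, Koll\'ar, and Xu~\cite{dfkx}, and for isolated singularities in~\cite{bps}. The version that we need is due to Koll\'ar~\cite{kollar}. In Sect.~\ref{motives}, we apply cdh-descent to these morphisms. Since the divisor is again of klt type, Thm.~\ref{topdegree} can be proved by induction on the dimension. For this, it is essential to allow non-isolated singularities. The same induction shows that the motives of $X$ and $Y$ differ by a Tate twist of an effective motive. This is a motivic counterpart of results of Burke~\cite{burke} on dual complexes and functors invariant under rationally connected fibrations. In Sect.~\ref{hodge}, we use it to reduce weight two to weight one, following an idea of Bloch and Srinivas~\cite{blochsrinivas}. To pass from $KH$-theory to $K$-theory, we use that the failure of excision and cdh-descent in $K$-theory is measured by cyclic homology~\cite{cortinas,chsw}, in the form established by Elmanto and Morrow~\cite{elmantomorrow}. The necessary estimate is proved in Sect.~\ref{ktheory}, and the theorems are deduced in Sect.~\ref{proofs}.

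A variety is an integral separated scheme of finite type over $\C$. A resolution is a projective birational morphism from a smooth variety. We write $A_{\Q}$ for $A \otimes \Q$, and we follow~\cite{kollarmori,bchm} for the terminology of birational geometry.

\section{Contractions}\label{contractions}

We call a birational morphism $\varphi \colon V \to Z$ of normal projective varieties an \emph{elementary contraction} if there is a normal $\Q$-Cartier prime divisor $S \subset V$ with the following properties:

(i) The divisor $-S$ is $\varphi$-ample.

(ii) There is a $\Q$-divisor $B_S$ such that $(S,B_S)$ is a klt pair and $-(K_S+B_S)$ is ample over $T = \varphi(S)$.

An elementary contraction may be small, and we make no assumption on its relative Picard number. This section establishes the following factorization. The use of a divisor with linearly independent coefficients in its proof is taken from Koll\'ar~\cite{kollar}.

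\begin{prop}\label{chain}Let $X$ be a projective variety of klt type. Then there exist a resolution $Y \to X$, whose exceptional locus is a simple normal crossings divisor, and a diagram
$$Y = V_0 \to Z_1 \leftarrow V_1 \to \cdots \to Z_r \leftarrow V_r = X$$
of varieties over $X$ in which every map is an isomorphism or an elementary contraction.
\end{prop}

\begin{proof}Let $(X,\Delta)$ be a klt pair. We choose a log resolution $f \colon Y \to X$ obtained by blowing up over a closed subset of codimension at least two, and let $E_1,\dots,E_l$ be the exceptional prime divisors. There is an $f$-ample divisor $H = -\sum h_\alpha E_\alpha$ with $h_\alpha > 0$, and the exceptional locus is the union of the $E_\alpha$. After a small perturbation, we may assume that the $h_\alpha$ are real numbers that are linearly independent over $\Q$. If $\Gamma = f_*^{-1}\Delta + \sum E_\alpha$, then
$$K_Y + \Gamma = f^*(K_X+\Delta) + G, \qquad G = \sum a_\alpha E_\alpha,$$
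where the $a_\alpha$ are positive rational numbers.

For $t > 0$, let $D_t = G + tH$. Since $H$ is $f$-ample, $D_t$ is $\R$-linearly equivalent over $X$ to the log canonical divisor of a klt pair on $Y$. It is big over $X$, as $f$ is birational. Hence, by~\cite{bchm}, it has an ample model $X_t$ over $X$, and $Y \dashrightarrow X_t$ is a $D_t$-non-positive birational contraction. For large $t$, the divisor $D_t$ is $f$-ample, so $X_t = Y$. For small $t$, it is effective and exceptional, so $X_t = X$. By the finiteness of ample models~\cite[Cor.~1.1.5]{bchm}, the model $X_t$ is constant on each of the open intervals obtained by removing finitely many points from $(0,\infty)$. Let $V$ be the model on one of these intervals $I$, and let $0 < \tau < \infty$ be an end point of $I$. We denote divisors on $Y$ and their images on $V$ by the same letters. On $V$, the divisor $D_\tau$ is nef over $X$, hence semi-ample over $X$ by the base-point-free theorem, and it defines a morphism $\varphi \colon V \to Z = X_\tau$. These morphisms form the diagram of the statement. We assume that $\varphi$ is not an isomorphism and show that it is elementary.

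On $V$, the divisor $D_t$ is $\R$-Cartier for all $t \in I$, and therefore, so is $H$. In the real vector space with basis the $E_\alpha$ that are not contracted, the $\R$-Cartier divisors form a subspace defined over $\Q$. This subspace contains a vector with linearly independent coordinates, so it is the whole space. Thus, every $E_\alpha$ is $\Q$-Cartier on $V$.

Fix $t \in I$. For a curve $C$ contracted by $\varphi$, we have $D_\tau \cdot C = 0$ and $D_t \cdot C > 0$. The rational numbers $v_\alpha = E_\alpha \cdot C$ therefore satisfy
$$\sum a_\alpha v_\alpha = \tau \sum h_\alpha v_\alpha \neq 0.$$
If we rescale the vector $(v_\alpha)$ so that the left-hand side is $1$, then the linear independence of the $h_\alpha$ determines it uniquely. It follows that every $E_\alpha$ is numerically equivalent over $Z$ to a real multiple of the $\varphi$-ample divisor $D_t$. On $V$, the divisor $D_t$ is exceptional and ample over $X$, so $-D_t$ is effective by the negativity lemma. As $D_t \cdot C > 0$, some $S = E_\beta$ satisfies $S \cdot C < 0$. Then $-S$ is $\varphi$-ample, which proves~(i).

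To prove~(ii), we choose an ample effective Cartier divisor $B$ on $V$ that does not contain $S$, and also write $B$ for its strict transform on $Y$. For $0 < \delta \ll \epsilon \ll 1$, the divisor $\tau H + \epsilon \sum_{\alpha \neq \beta} E_\alpha - \delta B$ is $f$-ample. Let $A$ be a general effective $\R$-divisor with small coefficients that is $\R$-linearly equivalent to it over $X$, and let
$$\Theta = f_*^{-1}\Delta + (1-\epsilon)\sum_{\alpha \neq \beta} E_\alpha + A.$$
Then $K_Y + E_\beta + \Theta + \delta B$ is $\R$-linearly equivalent over $X$ to $D_\tau$, and every divisor over $Y$ other than $E_\beta$ has positive log discrepancy for this pair. By letting $t \in I$ tend to $\tau$, we see that $Y \dashrightarrow V$ is $D_\tau$-non-positive, so log discrepancies do not decrease on passing to $V$. Hence, $(V,S+\Theta+\delta B)$ is plt, and so is $(V,S+\Theta)$. Moreover, $-(K_V+S+\Theta)$ is numerically equivalent over $Z$ to $\delta B$, which is ample. By adjunction, $S$ is normal and carries a klt boundary $B_S$ with $-(K_S+B_S)$ ample over $T$. Both conditions are open, so we may take $B_S$ to have rational coefficients.
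\end{proof}

\begin{lem}\label{elementary}Let $\varphi \colon V \to Z$ be an elementary contraction with divisor $S$, let $T = \varphi(S)$, and let $S \to T' \to T$ be the Stein factorization.

(i) The morphism $\varphi$ is an isomorphism over $Z \smallsetminus T$, the set $\varphi^{-1}(T)$ is equal to $S$, and $T' \to T$ is bijective.

(ii) The varieties $S$ and $T'$ are of klt type.

(iii) If $\tilde{S} \to S$ is a resolution, then the general fiber of $\tilde{S} \to T$ is smooth, rationally connected, and birational to the corresponding fiber of $S \to T$.
\end{lem}

\begin{proof}The fibers of $\varphi$ are connected, and every curve in a fiber is contained in $S$, because it has negative intersection with $S$. Together with Zariski's main theorem, this proves~(i). By adding a general ample $\Q$-divisor to $B_S$, we obtain a klt pair on $S$ whose log canonical divisor is $\Q$-linearly equivalent to a pull-back from $T'$. The base of such a fibration is of klt type by~\cite[Thm.~0.2]{ambro}, which proves~(ii). Finally, the general fiber of $S \to T'$ is a klt log Fano variety, and hence is rationally connected~\cite{zhang,haconmckernan}. This proves~(iii).
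\end{proof}

\section{Motives}\label{motives}

Let $DM$ be Voevodsky's category of geometric motives over $\C$ with rational coefficients~\cite{voevodsky}. We write $H^k(N,\Q(j)) = \Hom(N,\Q(j)[k])$ for $N \in DM$. If $N = M(X)$, this is the cdh-motivic cohomology of $X$. Let $\mathcal{D}_0 \subset DM$ be the thick subcategory generated by the motives of smooth projective varieties, and let $\mathcal{D}_1 = \mathcal{D}_0(1)$. The motive of every variety belongs to $\mathcal{D}_0$. Our aim in this section is the following result.

\begin{thm}\label{resolution}Let $X$ be a projective variety of klt type of dimension $n$, and let $f \colon Y \to X$ be a resolution.

(i) The map $f^* \colon H^{n+j}(X,\Q(j)) \to H^{n+j}(Y,\Q(j))$ is an isomorphism, for all $j \geqslant 0$.

(ii) The cone of $M(Y) \to M(X)$ belongs to $\mathcal{D}_1$.
\end{thm}

We will use three standard properties of motivic cohomology.

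(a) Let $V \to Z$ be a proper morphism that is an isomorphism over the complement of a closed subset $T$, and let $S$ be the inverse image of $T$. Then there is a distinguished triangle
$$M(S) \to M(V) \oplus M(T) \to M(Z) \to M(S)[1].$$

(b) For every scheme $V$ of finite type, $H^k(V,\Q(j))$ is zero for $k > \dim V + j$.

(c) Let $P$ be smooth and projective of dimension $d$. Then $H^k(P,\Q(j))$ is zero for $k > 2j$, and $H^{2d}(P,\Q(d)) = \CH_0(P)_{\Q}$. For $j \geqslant d$, the Gersten resolution shows that the product map
$$\CH_0(P)_{\Q} \otimes K_{j-d}^M(\C) \to H^{d+j}(P,\Q(j))$$
is surjective.

It follows from~(a) and noetherian induction that a finite bijective morphism induces an isomorphism of motives. It follows from~(a) and~(b) that a proper birational morphism between varieties of dimension $d$ induces a surjection on $H^{d+j}(-,\Q(j))$.

The first lemma is a well-known consequence of~\cite{blochsrinivas}.

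\begin{lem}\label{fibration}Let $g \colon P \to P'$ be a surjective morphism of smooth projective varieties with rationally connected general fiber. Then the cone of $M(P) \to M(P')$ belongs to $\mathcal{D}_1$.
\end{lem}

\begin{proof}A multisection of $g$, divided by its degree, defines a section $\sigma$ of $M(g)$. The projector $\pi = 1 - \sigma \circ M(g)$ takes the class of a general point of $P$ to a zero-cycle of degree zero on the fiber through that point. Hence, it annihilates $\CH_0(P)_{\Q}$. By the argument of Bloch and Srinivas~\cite{blochsrinivas}, $\pi$ is represented by a cycle supported on $D \times P$ for some divisor $D \subset P$. Therefore, $\pi$ factors through $M(\tilde{D})(1)[2]$, where $\tilde{D}$ is the disjoint union of resolutions of the components of $D$. The cone of $M(g)$ is a shift of the image of $\pi$, so it belongs to $\mathcal{D}_1$.
\end{proof}

\begin{lem}\label{step}Let $\varphi \colon V \to Z$ be an elementary contraction of varieties of dimension $n$, and suppose that Thm.~\ref{resolution}(i) holds in dimension $n-1$. Then
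$$\varphi^* \colon H^{n+j}(Z,\Q(j)) \to H^{n+j}(V,\Q(j))$$
is an isomorphism, for all $j \geqslant 0$.
\end{lem}

\begin{proof}Let $S$ and $T$ be as in Lemma~\ref{elementary}, let $d = n-1$, and let $e = \dim T$. By~(a) and~(b), there is an exact sequence of cohomology groups with coefficients in $\Q(j)$,
$$H^{d+j}(V) \oplus H^{d+j}(T) \to H^{d+j}(S) \to H^{n+j}(Z) \to H^{n+j}(V) \to 0.$$
We must show that the left-hand map is surjective. If $e = d$, then $S \to T$ is birational, and the map is already surjective on the second summand. So we assume that $e < d$ and choose a resolution $\tilde{S} \to S$. By hypothesis, the map $H^{d+j}(S) \to H^{d+j}(\tilde{S})$ is an isomorphism, and hence, it suffices to show that
$$H^{d+j}(V,\Q(j)) \to H^{d+j}(\tilde{S},\Q(j))$$
is surjective. These maps are linear over $K_*^M(\C)$. By~(c), it is therefore enough to treat the case $j = d$, where the target is $\CH_0(\tilde{S})_{\Q}$.

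Let $T^{\circ} \subset T$ be a smooth dense open subset over which $g \colon \tilde{S} \to T$ is smooth with fibers as in Lemma~\ref{elementary}(iii). The points of $g^{-1}(T^{\circ})$ generate $\CH_0(\tilde{S})$. We fix such a point $x$, and set $t = g(x)$, $F = \varphi^{-1}(t)$, and $\tilde{F} = g^{-1}(t)$. By lifting local coordinates on $T$, we find an open neighborhood $Z^{\circ} \subset Z$ of $t$ and a morphism $u \colon Z^{\circ} \to \mathbb{A}^e$ such that $T \cap Z^{\circ} \subset T^{\circ}$, the restriction of $u$ to $T \cap Z^{\circ}$ is \'etale, and $T \cap u^{-1}(0) = \{t\}$. Let $V^{\circ} = \varphi^{-1}(Z^{\circ})$, and let
$$\theta \in H^{2e}_{(u\varphi)^{-1}(0)}(V^{\circ},\Q(e))$$
be the pull-back of the fundamental class of the origin of $\mathbb{A}^e$.

We choose $m > 0$ such that $L = \mathcal{O}_V(mS)$ is invertible. Since $L$ is trivial outside $S$, the class $c_1(L)$ lifts to a class $\lambda \in H^2_S(V,\Q(1))$. The supports of $\theta$ and $\lambda$ intersect in $F$, which is closed in $V$. By excision, we obtain a class
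$$\xi = \theta \cdot \lambda \cdot c_1(L)^{d-e-1} \in H^{2d}_F(V^{\circ},\Q(d)) = H^{2d}_F(V,\Q(d)).$$
On $\tilde{S}$, the class $\lambda$ pulls back to $c_1(L)$, and the class $\theta$ pulls back to the fundamental class of $\tilde{F}$, because $u \circ g$ is smooth. Hence, the image of $\xi$ in $\CH_0(\tilde{S})_{\Q}$ is the zero-cycle $c_1(L)^{d-e} \cap [\tilde{F}]$. Its degree is non-zero, since $L^{-1}$ is ample on $F$ and $\tilde{F} \to F$ is birational. As $\tilde{F}$ is rationally connected, this zero-cycle is a non-zero multiple of the class of $x$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{resolution}]We argue by induction on $n$, the case $n \leqslant 1$ being trivial. Let us call a birational morphism of projective varieties of dimension $n$ good if it induces an isomorphism on $H^{n+j}(-,\Q(j))$, for all $j$, and an isomorphism of motives in the Verdier quotient $\mathcal{D}_0/\mathcal{D}_1$. If two of the morphisms $g$, $h$, and $g \circ h$ are good, then so is the third.

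A birational morphism $g$ of smooth projective varieties is good. Indeed, the map $g^*$ on $H^{n+j}(-,\Q(j))$ is surjective, as noted above, and is split by $g_*$, while the second condition follows from Lemma~\ref{fibration}. Since any two resolutions are dominated by a third, it suffices to treat the resolution of Prop.~\ref{chain}. By the two-out-of-three property, applied to the structure morphisms to $X$, we are reduced to showing that an elementary contraction $\varphi \colon V \to Z$ is good.

The first condition is Lemma~\ref{step}. For the second, property~(a) and Lemma~\ref{elementary}(i) identify the cone of $M(V) \to M(Z)$ with the cone of $M(S) \to M(T')$. We choose resolutions $\tilde{S} \to S$ and $\tilde{T} \to T'$ such that $S \to T'$ lifts to a morphism $\tilde{S} \to \tilde{T}$. By Lemma~\ref{elementary}(ii) and the inductive hypothesis, the two resolutions induce isomorphisms in $\mathcal{D}_0/\mathcal{D}_1$. By Lemmas~\ref{elementary}(iii) and~\ref{fibration}, so does $\tilde{S} \to \tilde{T}$. Hence, $M(S) \to M(T')$ is an isomorphism in $\mathcal{D}_0/\mathcal{D}_1$.
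\end{proof}

\begin{addendum}\label{quasiprojective}Let $X$ be a quasi-projective variety of klt type of dimension $n$. Then $H^{n+j}(X,\Q(j))$ is zero for $j < n$.
\end{addendum}

\begin{proof}If $X$ is projective, this follows from Thm.~\ref{resolution}(i) and~(c). In general, let $(X,\Delta)$ be klt, and let $X'$ be a normal projective closure of $X$. On a log resolution of $X'$ and the closure of $\Delta$, we consider the boundary given by the strict transform of $\Delta$ and the exceptional divisors with coefficient $1-\epsilon$. Its canonical model $\bar{X}$ over $X'$ exists by~\cite{bchm} and is of klt type. For small $\epsilon > 0$, the morphism $\bar{X} \to X'$ is an isomorphism over $X$.

The bound~(b) holds, with the Krull dimension, for schemes essentially of finite type. Hence, the local cohomology $H^k_x(X,\Q(j))$ at a point $x$ of codimension $c$ is zero for $k > c+j$. The coniveau spectral sequence then shows that $H^{n+j}(X,\Q(j))$ is generated by classes supported at closed points. These classes extend to $\bar{X}$, where they vanish.
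\end{proof}

\section{Hodge theory}\label{hodge}

The Hodge realization~\cite{huber,tubach} is an exact tensor functor $R$ from $DM^{\operatorname{op}}$ to the bounded derived category of graded-polarizable rational mixed Hodge structures, and the cohomology of $R(M(X))$ is $H^*(X)$. It induces regulator maps to absolute Hodge cohomology~\cite{beilinson},
$$r \colon H^k(N,\Q(j)) \to H^k_{\AH}(N,\Q(j)) = \Hom(\Q(-j),R(N)[k]).$$
We prove the following result about these maps.

\begin{thm}\label{regulator}Let $X$ be a projective variety of klt type.

(i) Every Hodge type $(p,q)$ of $W_{b-1}H^b(X)$ satisfies $p,q \geqslant 1$.

(ii) The regulator $H^k(X,\Q(j)) \to H^k_{\AH}(X,\Q(j))$ is an isomorphism if $j \leqslant 1$, or if $j = 2$ and $k \geqslant 6$.

(iii) Suppose that $W_3H^4(X)$ and $W_4H^5(X)$ are zero, and that the map to intersection cohomology $H^b(X) \to IH^b(X)$ is surjective for $b = 3$ and $b = 4$. Then $H^5(X,\Q(2))$ is zero.
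\end{thm}

The category of graded-polarizable mixed Hodge structures has homological dimension one. Hence, $\Ext^1$ is right exact, and there are natural exact sequences
\begin{equation}\label{ahsequence}
0 \to \Ext^1(\Q(-j),H^{k-1}(X)) \to H^k_{\AH}(X,\Q(j)) \to \Hom(\Q(-j),H^k(X)) \to 0.
\end{equation}
If $H$ is pure of weight $w \geqslant 2j$, then $\Ext^1(\Q(-j),H)$ is zero. For $w > 2j$, the weight filtration splits every extension, and for $w = 2j$, a polarization does. It follows that the left-hand term of~(\ref{ahsequence}) is zero if $W_{2j-1}H^{k-1}(X)$ is zero. The right-hand term is zero if $W_{2j}H^k(X)$ is zero. In particular, if $X$ is smooth and projective, then $H^k_{\AH}(X,\Q(j))$ is zero for $k > 2j$.

The first part of the next lemma is a known form of the comparison between $1$-motives and Hodge structures; see~\cite{barbierivialekahn,bps}.

\begin{lem}\label{weightone}The regulator $H^k(N,\Q(j)) \to H^k_{\AH}(N,\Q(j))$ is an isomorphism for all $k$, if $N \in \mathcal{D}_0$ and $0 \leqslant j \leqslant 1$, or if $N \in \mathcal{D}_1$ and $j = 2$.
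\end{lem}

\begin{proof}The second case follows from the first by a Tate twist. In the first case, the objects $N$ for which the statement holds form a thick subcategory, so we may assume that $N = M(P)$ with $P$ a smooth projective variety. For $j = 0$, both sides are $\Q$ in degree zero. For $j = 1$, the remarks above show that both sides are zero unless $k = 1$ or $k = 2$. In degree one, the regulator is the logarithm $\C^* \otimes \Q \to \C/\Q(1)$. In degree two, it is given on $\operatorname{Pic}(P)_{\Q}$ by the first Chern class and the Abel-Jacobi map. It is bijective by the Lefschetz theorem on $(1,1)$-classes and the Abel-Jacobi theorem for divisors.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{regulator}]Let $f \colon Y \to X$ be the resolution of Prop.~\ref{chain}, and let $N$ be the cone of $M(Y) \to M(X)$. It belongs to $\mathcal{D}_1$ by Thm.~\ref{resolution}(ii). Hence, every Hodge type $(p,q)$ in the cohomology of $R(N)$ satisfies $p,q \geqslant 1$. Since $W_{b-1}H^b(X)$ maps to zero in $H^b(Y)$, it is a subquotient of this cohomology. This proves~(i).

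For $j \leqslant 1$, statement~(ii) is a case of Lemma~\ref{weightone}. In the rest of the proof, we omit the coefficients $\Q(2)$ from motivic and absolute Hodge cohomology. For $k \geqslant 5$, we have the exact sequence
\begin{equation}\label{conesequence}
H^{k-1}(M(X)) \to H^{k-1}(M(Y)) \xrightarrow{\partial} H^k(N) \to H^k(M(X)) \to 0,
\end{equation}
which the regulator maps to the corresponding exact sequence in absolute Hodge cohomology. The regulator is an isomorphism on $H^k(N)$ by Lemma~\ref{weightone}. For $k \geqslant 6$, the second term is zero in both sequences, and~(ii) follows.

To prove~(iii), let $E_\alpha$ be the components of the exceptional divisor, and let $U \subset Y$ be its complement, which we also view as an open subset of $X$. By the decomposition theorem~\cite{bbd}, $H^b(Y)$ and $IH^b(X)$ have the same image in $H^b(U)$. By~\cite[Cor.~8.2.8]{deligne}, the kernel of $H^b(Y) \to H^b(U)$ is generated by the images of the Gysin maps of the $E_\alpha$. Therefore, the hypothesis implies that
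$$H^b(X) \oplus \bigoplus_\alpha H^{b-2}(E_\alpha)(-1) \to H^b(Y)$$
is surjective for $b = 3$ and $b = 4$. For $b = 3$, this map induces a surjection on $\Ext^1(\Q(-2),-)$. For $b = 4$, its source is pure of weight four, because $W_3H^4(X)$ is zero, so the map is split and induces a surjection on $\Hom(\Q(-2),-)$. We conclude from~(\ref{ahsequence}) that $H^4_{\AH}(M(Y))$ is generated by the images of $H^4_{\AH}(M(X))$ and of the groups $H^2_{\AH}(E_\alpha,\Q(1)) = \operatorname{Pic}(E_\alpha)_{\Q}$. The first image is annihilated by $\partial$, and the others consist of regulators of cycles on $Y$. On the other hand, the hypothesis on weights shows that $H^5_{\AH}(M(X))$ is zero, so $\partial \colon H^4_{\AH}(M(Y)) \to H^5_{\AH}(N)$ is surjective. It follows that the map $\partial$ in~(\ref{conesequence}) is surjective for $k = 5$, as required.
\end{proof}

\section{$K$-theory}\label{ktheory}

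Let $\Q(j)^{\mot}$ be the rational motivic complexes of Elmanto and Morrow, and let $\Q(j)^{\mathrm{cdh}}$ be the complexes that calculate the groups $H^k(-,\Q(j))$ considered above. We need the following results from~\cite[Thm.~1.1 and Sect.~4]{elmantomorrow}. The complexes $\Q(j)^{\mot}$ satisfy Zariski descent and agree with $\Q(j)^{\mathrm{cdh}}$ on smooth varieties. There are natural and compatible decompositions
\begin{equation}\label{decomposition}
K(X)_{\Q} \simeq \bigoplus_{j \geqslant 0} \Q(j)^{\mot}(X)[2j], \qquad
KH(X)_{\Q} \simeq \bigoplus_{j \geqslant 0} \Q(j)^{\mathrm{cdh}}(X)[2j].
\end{equation}
Moreover, the cone of $\Q(j)^{\mot}(X) \to \Q(j)^{\mathrm{cdh}}(X)$ is
\begin{equation}\label{cone}
\operatorname{cone}\big( R\Gamma(X,L\Omega^{<j}_{-/\Q}) \to R\Gamma_{\mathrm{cdh}}(X,\Omega^{<j}_{-/\Q}) \big)[-1],
\end{equation}
where $L\Omega^{<j}$ is the derived de~Rham complex modulo the $j$th step of the Hodge filtration. We write $\DB_X^p$ for the $p$th Du~Bois complex, which calculates the cdh-cohomology of $\Omega^p_{-/\C}$ on the open subsets of $X$~\cite{huberjorder,shen}. The result of this section is the following comparison.

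\begin{thm}\label{comparison}Let $X$ be a projective variety of klt type of dimension $n$. Then
$$H^k_{\mot}(X,\Q(j)) \to H^k(X,\Q(j))$$
is an isomorphism if $j \leqslant 1$ or $k \geqslant n+j$. It is also an isomorphism for $(k,j) = (n+1,2)$, provided that $\DB_X^1$ is concentrated in degree zero and the singular locus of $X$ has dimension at most $n-3$.
\end{thm}

The relation between Du~Bois complexes and $K$-regularity is studied by Shen~\cite{shen}. The spectral sequence argument in the proof of the next lemma is also known; compare~\cite{mopw}. We use the convention that a set of negative dimension is empty.

\begin{lem}\label{support}Let $X$ be a projective variety of klt type of dimension $n$. Then for all $p \geqslant 0$ and $q \geqslant 1$, the support of $\mathcal{H}^q(\DB_X^p)$ has dimension at most $n-2-q$.
\end{lem}

\begin{proof}We use induction on $n$. If $n \leqslant 1$, then $X$ is smooth, so let $n \geqslant 2$. We first show that $\mathcal{H}^q(\DB_X^p)$ is zero for $q \geqslant n-1$. Rational singularities are Du~Bois~\cite{kovacs}, so $\DB_X^0 \simeq \mathcal{O}_X$. Moreover, $\mathcal{H}^q(\DB_X^p)$ is zero for $p+q > n$ on every variety of dimension $n$~\cite[Exp.~V]{gnpp}. This leaves the case $(p,q) = (1,n-1)$. We consider the spectral sequence of analytic sheaves
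$$E_1^{p,q} = \mathcal{H}^q(\DB_X^p) \Rightarrow \mathcal{H}^{p+q}(\C_X).$$
The only differential into $E^{1,n-1}$ starts from $E_1^{0,n-1} = 0$, and the differentials out of it end in total degree $n+1$, where all terms are zero. As the abutment is zero in degree $n$, so is $E_1^{1,n-1}$.

Next, let $1 \leqslant q \leqslant n-2$, and let $H \subset X$ be a general very ample divisor. It is again of klt type, and by~\cite{svv}, there is a distinguished triangle
$$\DB_H^{p-1} \otimes \mathcal{O}_H(-H) \to \DB_X^p \otimes^L \mathcal{O}_H \to \DB_H^p \to \DB_H^{p-1} \otimes \mathcal{O}_H(-H)[1].$$
Since $H$ contains no associated point of the cohomology sheaves of $\DB_X^p$, the $q$th cohomology sheaf of the second term is $\mathcal{H}^q(\DB_X^p) \otimes \mathcal{O}_H$. By induction, its support has dimension at most $n-3-q$. The statement follows.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{comparison}]Let $\mathcal{C}^p$ be the cone of $L\Omega^p_{X/\C} \to \DB_X^p$. Its cohomology sheaves are supported on the singular locus, which has dimension at most $n-2$, and in positive degrees they agree with those of $\DB_X^p$. Hence, Lemma~\ref{support} and the hypercohomology spectral sequence show that $H^m(X,\mathcal{C}^p)$ is zero for $m > n-2$.

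The complex $L\Omega^p_{-/\Q}$ has a natural finite filtration with graded pieces $\Omega^a_{\C/\Q} \otimes_{\C} L\Omega^{p-a}_{-/\C}$. It follows that the complex~(\ref{cone}) has a finite filtration with graded pieces
$$\Omega^a_{\C/\Q} \otimes_{\C} R\Gamma(X,\mathcal{C}^{p-a})[-p-1], \qquad 0 \leqslant a \leqslant p < j.$$
Its cohomology is therefore zero in degrees greater than $n+j-2$, which proves the statement for $k \geqslant n+j$. Since $X$ is Du~Bois, the complex $\mathcal{C}^0$ is zero. Hence, the complex~(\ref{cone}) is zero for $j \leqslant 1$ and is $R\Gamma(X,\mathcal{C}^1)[-2]$ for $j = 2$. Under the additional hypotheses, $\mathcal{C}^1$ lies in non-positive degrees and has support of dimension at most $n-3$. Then $R\Gamma(X,\mathcal{C}^1)[-2]$ has no cohomology in degrees $n$ and $n+1$, which proves the last statement.
\end{proof}

\section{Proof of Theorems~\ref{main}--\ref{zerocycles}}\label{proofs}

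Thm.~\ref{topdegree} is contained in Thm.~\ref{resolution} and Addendum~\ref{quasiprojective}. Before proving the remaining theorems, we recall the conditions on singularities that appear in them.

Let $X$ be a normal projective variety of dimension $n$ with dualizing complex $\omega_X^{\bullet}$, and let $\mathbf{D} = R\mathcal{H}om(-,\omega_X^{\bullet})[-n]$. One says that $X$ has \emph{pre-$m$-rational} singularities if $\mathbf{D}(\DB_X^{n-p})$ is concentrated in degree zero for $p \leqslant m$. One says that $X$ satisfies $D_m$ if the canonical map $\DB_X^p \to \mathbf{D}(\DB_X^{n-p})$ is an isomorphism for $p \leqslant m$. We use the following results from~\cite{parkpopa,dor,svv}; see also the preliminaries of~\cite{bps}.

(1) If $X$ has pre-$m$-rational singularities, then $X$ satisfies $D_m$, and $\DB_X^p$ is concentrated in degree zero for $p \leqslant m$.

(2) If $X$ satisfies $D_m$, then $H^b(X) \to IH^b(X)$ induces an isomorphism on $\gr_F^p$, for all $b$ and all $p \leqslant m$.

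(3) If $X$ satisfies $D_m$ and $n \geqslant 2m+2$, then $W_{b-i}H^b(X)$ is zero, for all $i \geqslant n-2m-1$ and $b \leqslant 2n-i$.

(4) If $X$ satisfies $D_m$ and $n \leqslant 2m+2$, then $X$ is a rational homology manifold.

\begin{proof}[Proof of Thm.~\ref{weighttwo}]The exact sequence follows from Thm.~\ref{regulator}(ii) and~(\ref{ahsequence}). Suppose that $X$ satisfies $D_m$, and let $k \geqslant 5$.

Assume first that $m \geqslant 2$. By~(2) and Hodge symmetry, the kernel and cokernel of $H^b(X) \to IH^b(X)$ only have Hodge types $(p,q)$ with $p,q \geqslant 3$, and hence, have weights at least six. Since $IH^b(X)$ is pure of weight $b$, the map is surjective for $b \leqslant 5$, and its kernel contains $W_{b-1}H^b(X)$. Thus, $W_4H^k(X)$ and $W_3H^{k-1}(X)$ are zero. The vanishing of $H^k(X,\Q(2))$ now follows from the exact sequence, for $k \geqslant 6$, and from Thm.~\ref{regulator}(iii), for $k = 5$.

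Assume next that $m \leqslant 1$ and $k \geqslant n+2-m$. If $k \geqslant n+2$, then the group is zero by property~(b) of Sect.~\ref{motives} and Thm.~\ref{topdegree}. There remains the case $m = 1$ and $k = n+1$, where $n \geqslant 4$. By~(3) with $i = n-3$, the groups $W_4H^{n+1}(X)$ and $W_3H^n(X)$ are zero. For $n \geqslant 5$, we conclude by the exact sequence. For $n = 4$, we have $H^b(X) = IH^b(X)$ by~(4), and Thm.~\ref{regulator}(iii) applies.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{main}]Let $i > 0$. The group $H^{2j+i}(X,\Q(j))$ is zero for $j > n-i$ by property~(b) of Sect.~\ref{motives}, and for $j = n-i$ by Thm.~\ref{topdegree}. Hence,~(\ref{decomposition}) gives
\begin{equation}\label{khsum}
KH_{-i}(X)_{\Q} = \bigoplus_{0 \leqslant j < n-i} H^{2j+i}(X,\Q(j)).
\end{equation}
Moreover, if $i \geqslant n-2$, then $2j+i \geqslant n+j$ for all $j \geqslant 2$, so Thm.~\ref{comparison} shows that $K_{-i}(X)_{\Q} \to KH_{-i}(X)_{\Q}$ is an isomorphism.

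For $i = n-2$, the sum~(\ref{khsum}) has the two terms $H^{n-2}(X,\Q(0))$ and $H^n(X,\Q(1))$, which we evaluate by Thm.~\ref{regulator}(ii) and~(\ref{ahsequence}). Since $n \geqslant 3$, Thm.~\ref{regulator}(i) shows that $W_0H^{n-2}(X)$ and $W_1H^{n-1}(X)$ are zero and that $W_2H^n(X)$ is pure of type $(1,1)$. Therefore, the first term is zero, and the second is
$$\Hom(\Q(-1),H^n(X)) = \gr_2^WH^n(X).$$
This proves~(i).

In the situation of~(ii), only weights $j \leqslant 2$ occur in~(\ref{khsum}). Weight two occurs only for $i = n-3$, and then in degree $n+1 \geqslant 6$. By Thm.~\ref{regulator}(ii), every term is therefore isomorphic to the corresponding absolute Hodge cohomology group. The hypothesis shows that $W_{2j}H^{2j+i}(X)$ and $W_{2j-1}H^{2j+i-1}(X)$ are zero, so these groups are zero by~(\ref{ahsequence}).

In the situation of~(iii), the variety $X$ satisfies $D_1$ by~(1), and the hypothesis on weights in~(ii) holds for $i \geqslant n-3$ by~(3). The terms of~(\ref{khsum}) with $j \leqslant 1$ vanish as before, and $H^{n+1}(X,\Q(2))$ is zero by Thm.~\ref{weighttwo}. This proves the statement for $KH$-theory, and also the statement for $K$-theory if $i \geqslant n-2$. Finally, if $i = n-3 \geqslant s$, then~(1) and Thm.~\ref{comparison} show that $K_{-i}(X)_{\Q} \to KH_{-i}(X)_{\Q}$ is again an isomorphism.
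\end{proof}

For the last proof, we use two theorems of Levine about a normal complex projective variety $X$ with resolution $Y$. The first states that the kernel of the cycle map $\CH_0^{LW}(X) \to K_0(X)$ is a torsion group~\cite{levine2}. The second states that the Albanese map to $\operatorname{Alb}(Y)$ is injective on the torsion subgroup of $\CH_0^{LW}(X)$~\cite{levine1}.

\begin{proof}[Proof of Thm.~\ref{zerocycles}]Since $\CH_0(Y)$ is a birational invariant, we may assume that $Y \to X$ is an isomorphism over the smooth locus of $X$. The map of the statement is surjective, because $\CH_0(Y)$ is generated by the points of any dense open subset.

Let $n = \dim X$, and let $x \in X$ be a smooth closed point. By excision and purity, the cohomology of $\Q(j)^{\mot}$ in degree $2j$ with support in $x$ is zero for $j \neq n$. The class of $x$ in $K_0(X)_{\Q}$ comes from $K$-theory with support in $x$, and hence, it lies in the summand $H^{2n}_{\mot}(X,\Q(n))$ of~(\ref{decomposition}). By Thms.~\ref{comparison} and~\ref{topdegree}, this summand injects into $K_0(Y)_{\Q}$.

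Now let $z \in \CH_0^{LW}(X)$ be an element that maps to zero in $\CH_0(Y)$. Its class in $K_0(Y)$ is zero, and therefore, so is its class in $K_0(X)_{\Q}$. By the first theorem of Levine, $z$ is a torsion element. It maps to zero in $\operatorname{Alb}(Y)$, so the second theorem shows that $z = 0$.
\end{proof}

\end{document}
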